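# Delaunay triangulations at logarithmic cost per face in every fixed dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a deterministic algorithm that computes the Delaunay triangulation of $n$ points in general position in $\mathbb R^d$ in $O(f\log n)$ time and $O(f)$ space. Here $d$ is any constant and $f\ge n$ is the size of the output. For $d\ge5$, no bound of the form $f\log^{O(1)}n$ was known without an assumption on the spread of the points. For $d=3$ and $d=4$, the previous bounds were $O(f\log^2 n)$ and $O(f\log^3 n)$.

## 1. Introduction

The Delaunay triangulation of $n$ points in $\mathbb R^d$ has between $\Theta(n)$ and $\Theta(n^{\lceil d/2\rceil})$ faces. Chazelle's convex hull algorithm [7] constructs it in worst-case optimal time. A long-standing question is whether it can be constructed in time nearly linear in its actual number of faces $f$. This is the Delaunay–Voronoi case of the output-sensitive convex hull problem.

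The best previous bounds known to us are below, all stated for Delaunay triangulations in $\mathbb R^d$. The *spread* $\Delta$ is the ratio of the largest to the smallest interpoint distance.

| Source | Dimension | Time |
|---|---|---|
| Seidel [19] | any | $O(n^2+f\log n)$ |
| Seidel, with linear programming queries [5, 14] | any | $n^{2-2/(\lceil d/2\rceil+1)}\log^{O(1)}n+O(f\log n)$ |
| Chan, Snoeyink, Yap [6] | any | $((nf)^{1-1/e}+fn^{1-2/e})\log^{O(1)}n$, where $e=\lceil (d+1)/2\rceil$ |
| Chan, Snoeyink, Yap [6] | 3 | $O(f\log^2 n)$ |
| Amato, Ramos [1] | 4 | $O(f\log^3 n)$ |
| Miller, Sheehy [17] | any | $O(f\log n\log\Delta)$ |

For $d\ge5$ and $f=\Theta(n)$, each bound that is independent of the spread is at least $n^{4/3}$. The factor $\log\Delta$ is always $\Omega(\log n)$ and is not bounded in terms of $n$. Randomized incremental construction [8] does not answer the question either. Its cost depends on the triangulations of random subsets, which can be much larger than $f$.

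**Theorem 1.** Fix $d\ge2$. Let $P\subset\mathbb R^d$ consist of $n\ge d+2$ points, with no $d+1$ on a hyperplane and no $d+2$ on a sphere. Let $f$ be the number of faces of its Delaunay triangulation. The Delaunay triangulation and Voronoi diagram of $P$ can be computed deterministically in $O(f\log n)$ time and $O(f)$ space.

The model is the real RAM with arithmetic, square roots and comparisons, without a floor function. Constants depend only on $d$. The bound is within a logarithmic factor of optimal for every $f$, and it is optimal for $f=O(n)$ (Section 6).

### Method and credit

We build on the approach of Miller, Sheehy and Velingker [18] to mesh generation. They surround the input with a hierarchically well-spaced set of Steiner points, using constant-size cages. They fix an insertion order that keeps all work local, and they probe cells by linear programming instead of constructing them. Their output is a well-spaced superset and an approximate Delaunay graph on it.

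The plan of adding Steiner points and then removing them to recover the exact triangulation is due to Miller and Sheehy [17]. Two new ingredients give Theorem 1.

1. **A hierarchy with constant visibility (Sections 3 and 4).** We construct $O(n)$ Steiner points in $O(\log n)$ levels, so that any point of space can be a Delaunay neighbor of only $O(1)$ points per level. Linear-size Steiner sets go back to Bern, Eppstein and Gilbert [2]. Choosing levels by counting rather than by scale follows NetMesh [16] and skip quadtrees [12].

2. **Deletion that pays a logarithm only for new output (Section 5).** Devillers [9] deletes a Delaunay vertex using Seidel's shelling, at logarithmic cost for every simplex that changes. We delete a Steiner point at constant cost per changed simplex, plus logarithmic cost per newly found face of the final triangulation. One step of our procedure resembles Shewchuk's star splaying [20].

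## 2. Preliminaries

We write $B(c,r)$ for the closed ball with center $c$ and radius $r$.

### 2.1 Cited tools

**(T1) Fair split tree [4].** In $O(n\log n)$ time one can build a binary tree whose leaves are the points of $P$, with the following properties. Let $P_v$ be the set of points below node $v$, and let $\ell(v)$ be the longest side of its bounding box. Each non-root node $v$ has an axis-parallel *outer box* that contains $P_v$ and has all sides at least $\ell(\mathrm{parent}(v))/3$. Nodes with disjoint point sets have outer boxes with disjoint interiors.

**(T2) Well-separated pairs [4].** For a set $X$ of $m$ points, one can compute in $O(m\log m)$ time a list of $O(m)$ ordered pairs of distinct points of $X$ with the following property. For all distinct $u,v\in X$, some listed pair $(x,x')$ satisfies $|x-u|,|x'-v|\le|u-v|/4$.

**(T3) Linear programming [15].** A linear program in two variables can be solved in deterministic linear time.

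**(T4) Search trees [13].** There are balanced search trees with logarithmic search time in which insertion and deletion at a given position take constant amortized time.

**Lemma 2.** In $O(n\log n)$ time one can order $P$ as $p_0,\dots,p_{n-1}$ so that the following holds. For every ball $B(c,r)$ there is a union $I$ of $O(1)$ intervals of the order with $P\cap B(c,r)\subseteq I\subseteq B(c,2r)$.

*Proof.* Use the leaf order of (T1). The case $r=0$ is trivial. Otherwise, take the maximal nodes $v$ such that $P_v$ meets $B(c,r)$ and $\ell(v)\le r/\sqrt d$. Let $I$ be the union of their point sets. Each of these sets is an interval of diameter at most $r$, so both inclusions hold.

If such a node is not the root, its outer box contains a cube of side $r/(3\sqrt d)$ that meets $B(c,r)$. These cubes have disjoint interiors and lie in $B(c,2r)$, so there are $O(1)$ of them. ∎

### 2.2 The polytope of empty spheres

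Consider the $(d+2)$-dimensional vector space of functions
$$\varphi(x)=\alpha|x|^2+\langle\beta,x\rangle+\gamma,$$
and set $\varphi(\infty)=\alpha$. Our *sites* are the input points, the candidate Steiner points defined later, and the symbol $\infty$. We will have:

**(G1)** No nonzero $\varphi$ vanishes at $d+2$ sites.

For $P\cup\{\infty\}$, this is the hypothesis of Theorem 1.

Fix a *frame* $F$ consisting of $\infty$ and $d+1$ input points. Call the remaining input points $P^\circ=P\setminus F$ *ordinary*. For a set of sites $Z\supseteq F$, define
$$H=\Big\{\varphi:\sum_{z\in F}\varphi(z)=1\Big\},\qquad Q(Z)=\{\varphi\in H:\varphi(z)\ge0\text{ for all }z\in Z\}.$$
We say that $\varphi$ *satisfies* $z$ if $\varphi(z)\ge0$, and that $z$ is *tight* at $\varphi$ if $\varphi(z)=0$.

By (G1), at most $d+1$ sites are tight at any point of $H$. Their constraints have linearly independent normals within $H$, because their evaluation functionals are independent and vanish at that point, while the functional defining $H$ does not. Also, $Q(F)$ is a simplex, and a positive multiple of $|x|^2+1$ lies in the interior of $Q(Z)$. Hence $Q(Z)$ is a bounded simple polytope of dimension $d+1$.

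Let $\mathcal D(Z)$ be the family of subsets of $Z$ on which some $\varphi\in Q(Z)$ vanishes. By the standard lifting map, $\mathcal D(Z)$ is the Delaunay triangulation of $Z\setminus\{\infty\}$, with $\infty$ joined to the boundary of the convex hull. Its members of size $d+1$ are called *cells*, and they correspond to the vertices of $Q(Z)$. Two sites are *neighbors* if they lie in a common cell.

For $\varphi\in Q(Z)$, the set $\{x\in\mathbb R^d:\varphi(x)\le0\}$ is empty, a closed ball, or a closed halfspace. Its interior contains no point of $Z$.

## 3. The Steiner points

### 3.1 Construction

Order $P$ by Lemma 2 and put $L=\lceil\log_2 n\rceil$. Define
$$X_j=\{p_i: 2^{L-j}\text{ divides } i\}\qquad(0\le j\le L).$$
Then $X_0=\{p_0\}$, $X_L=P$ and $|X_j|\le2^j$.

Let $\varepsilon=1/200$. Fix a finite *cage* $\Gamma$ in the interior of $B(0,33)$ such that every point of $B(0,33)$ is at distance less than $\varepsilon$ from $\Gamma$.

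For each $j=1,\dots,L$, apply (T2) to $X_j$. For each listed pair $(x,x')$ and each $g\in\Gamma$, create the *candidate*
$$s=x+|x-x'|\,g.$$
It has *level* $j$, *anchors* $x,x'$, and *scale* $r(s)=|x-x'|$. There are $O(n)$ candidates, and generating them takes $O(n\log n)$ time.

We perturb the candidates, but not $P$, by independent infinitesimals, as in symbolic perturbation [11]. This preserves the strict inequalities defining the cages. It ensures (G1), and also:

**(G2)** Let $s$ be a candidate. If $\varphi\ne\varphi'$ in $H$ each vanish at $d+1$ sites other than $s$, then $\varphi(s)\ne\varphi'(s)$.

Indeed, $\varphi-\varphi'$ is a nonzero polynomial that does not depend on $s$. Every geometric test below is the sign of a bounded-degree polynomial in the data of $O(1)$ sites, so it still takes constant time. The execution agrees with one on a sufficiently small real perturbation, and we reason about that perturbation.

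Start with $M=F$ and consider the candidates in order of increasing level. *Accept* $s$, adding it to $M$, if its distance from every finite point of $M$ is at least $\varepsilon r(s)$. The accepted candidates are the *Steiner points*.

Let $M_j$ be the set $M$ after level $j$, with $M_0=F$. We treat the ordinary points as one more level, setting $M_{L+1}=M_L\cup P$ and $X_{L+1}=P$.

Every Steiner point $s$ is within $34r(s)$ of both its anchors. Distinct Steiner points satisfy
$$|s-s'|\ge\varepsilon\min\{r(s),r(s')\}.\tag{1}$$

**Lemma 3 (density).** Let $j\le L$, let $u,v\in X_j$ be distinct, and put $\rho=|u-v|$. Every point of $B(u,16\rho)$ is at distance less than $\rho/64$ from $M_j$.

*Proof.* Take the pair $(x,x')$ given by (T2), and put $r=|x-x'|$. Then $\rho/2\le r\le3\rho/2$, and $B(u,16\rho)\subseteq B(x,33r)$. Every point of this ball is within $\varepsilon r$ of a candidate of the pair. That candidate is either accepted or within $\varepsilon r$ of $M_j$. Finally, $2\varepsilon r\le3\rho/200<\rho/64$. ∎

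### 3.2 Constant visibility

For $1\le j\le L+1$, say that $y,w\in\mathbb R^d$ *see each other at level $j$* if both lie in a closed ball or closed halfspace whose interior avoids $M_{j-1}$. By Section 2.2:

$$\text{if } Z\supseteq M_{j-1},\ \varphi\in Q(Z)\text{ and }\varphi(y),\varphi(w)\le0,\text{ then } y \text{ sees } w \text{ at level } j.\tag{2}$$

**Lemma 4 (visibility).** For $1\le j\le L+1$, every $y\in\mathbb R^d$ sees only $O(1)$ points of $M_j$ at level $j$.

*Proof.* **Step 1: the visible region lies in a shell.** We find a point $c$ and numbers $0\le a<b\le\infty$ such that

- no $x\in X_{j-1}$ has $a<|x-c|<b$; and
- everything seen by $y$ lies in $\Omega=\{x:4a\le|x-c|\le b/4\}$.

Let $C$ be a closed ball or halfspace that contains $y$ and whose interior avoids $M_{j-1}$. A halfspace has infinite radius. We use the following observation.

$(*)$ If $C$ has radius at least $\varrho$ and $w\in C$, then some point within $\varrho$ of $w$ is at distance at least $\varrho$ from $M_{j-1}$.

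To see this, take the center of a ball of radius $\varrho$ that lies in $C$ and contains $w$.

Let $u$ be a nearest point of $X_{j-1}$ to $y$, and put $\delta=|y-u|$.

*Case 1: some $v\in X_{j-1}\setminus\{u\}$ has $\rho=|u-v|\in[\delta/8,8\delta]$.* We have $B(y,\delta/8)\subseteq B(u,16\rho)$ and $\rho/64\le\delta/8$. By Lemma 3 and $(*)$, the radius of $C$ is less than $\delta/8$. Hence $C\subseteq B(y,\delta/4)$. Take $(c,a,b)=(y,0,\delta)$.

*Case 2: there is no such $v$.* Take $c=u$. Among the distances from $u$ to points of $X_{j-1}$, including zero, let $a$ be the largest that is at most $\delta/8$. Let $b$ be the next larger distance, or $\infty$ if there is none. Then $b>8\delta$.

If $b<\infty$, apply Lemma 3 with $\rho=b$ and $(*)$ at $y$. The radius of $C$ is less than $b/16$, so $C\subseteq B(y,b/8)\subseteq B(u,b/4)$.

Suppose that $a>0$ and some $w\in C$ has $|w-u|<4a$. Since $\delta\ge8a$, we have $|y-w|>4a$, so $C$ has radius greater than $a$. Then $(*)$ gives a point of $B(u,5a)$ at distance at least $a$ from $M_{j-1}$. This contradicts Lemma 3 with $\rho=a$. Thus $C\subseteq\Omega$.

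**Step 2: few points of $X_j$ lie near the shell.** Let
$$Y=\{x\in X_j:2a<|x-c|\le b/3\}.$$
Apply Lemma 2 to $B(c,b/3)$ and $B(c,a)$, obtaining $I_{\rm out}$ and $I_{\rm in}$. If $b=\infty$, take $I_{\rm out}=P$.

The set $I_{\rm out}\setminus I_{\rm in}$ is a union of $O(1)$ intervals. It contains $Y$ and avoids $X_{j-1}$. An interval that avoids $X_{j-1}$ contains at most one point of $X_j$. Hence $|Y|=O(1)$.

**Step 3: few Steiner points lie in the shell.** Let $s\in M_j\cap\Omega$ be a Steiner point, with scale $r$. Its anchors lie in $X_j$. We assign to $s$ one of $O(1)$ pairs $(o,\lambda)$, with $\lambda>0$, such that
$$|s-o|\le69\lambda\quad\text{and}\quad r\ge\lambda/408.\tag{3}$$

- If an anchor is farther than $b/3$ from $c$, then $34r\ge b/3-b/4$. Take $(o,\lambda)=(c,b)$.
- If both anchors $x,x'$ lie in $Y$, take $(o,\lambda)=(x,|x-x'|)$.
- Otherwise one anchor lies in $B(c,2a)$, and the other, say $x^*$, lies in $B(c,2a)\cup Y$. Take $o=c$ and $\lambda=\max\{2a,|x^*-c|\}$, which has at most $|Y|+1$ possible values. Then $r\le2\lambda$, so $|s-c|\le2a+34r\le69\lambda$. Since $|s-c|\ge4a$, we also have $34r\ge2a$. Therefore $\lambda\le2a+r\le35r$.

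By (1), (3) and a volume argument, each pair is assigned to $O(1)$ Steiner points.

The other finite points of $M_j$ are the $d+1$ frame points and, if $j=L+1$, the ordinary points. In the latter case $X_{j-1}=P$, so $P\cap\Omega\subseteq\{c\}$. ∎

## 4. Triangulating the enlarged set

**Lemma 5.** The Steiner points and $\mathcal D(M_{L+1})$ can be computed in $O(n\log n)$ time and $O(n)$ space.

*Proof.* We use incremental construction with conflict lists [8], in our deterministic order. Maintain the vertices and edges of $Q(M)$, starting with the simplex $Q(F)$. Process the candidates by level, and then insert the ordinary points.

A point is *pending* if it has not yet been processed. A pending point $y$ *conflicts* with a vertex $\varphi$ if $\varphi(y)<0$. We store all conflicts in doubly linked lists, accessible from both sides.

During level $j$ we have $M_{j-1}\subseteq M\subseteq M_j$. By (2), a pending point sees every finite site of every cell with which it conflicts. By Lemma 4, it has $O(1)$ conflicts.

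Let $z$ be the next point, and let $w$ be its nearest finite point in $M$. The ball with diameter $zw$ is empty, so inserting $z$ would make $z$ and $w$ neighbors. Thus $w$ belongs to a cell in conflict with $z$. The acceptance test therefore takes constant time.

To insert $z$, cut off its $O(1)$ conflicting vertices. Each new vertex lies on an edge of $Q(M)$ between a removed vertex and a surviving vertex. It is a convex combination of these two, so we find its conflicts by scanning their lists.

It remains to bound these scans. The two cells at the ends of such an edge share $d$ sites, and hence a finite site $w$. If $y$ is scanned, then $y$ sees $w$ and $w$ sees $z$, both at level $j$. By Lemma 4, a fixed $y$ allows only $O(1)$ choices of $w$, and each $w$ allows only $O(1)$ choices of $z$.

Each point is therefore scanned $O(1)$ times per level, for a total time of $O(nL)$. There are $O(n)$ cells and conflicts at any moment. ∎

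## 5. Deleting a Steiner point

**Lemma 6 (deletion).** Let $P\cup F\subseteq Z\subseteq M_{L+1}$. Let $s\in Z$ be a Steiner point with $O(1)$ non-ordinary neighbors in $\mathcal D(Z)$. Let $m$ be the number of cells containing $s$. Let $k$ be the number of subsets of $P^\circ$ in $\mathcal D(Z\setminus\{s\})\setminus\mathcal D(Z)$.

Given the $m$ cells containing $s$, the cells created by deleting $s$ can be found in $O(m+k\log n)$ time and $O(m+k)$ additional space.

The new cells are the vertices of a cap of $Q(Z\setminus\{s\})$. A standard sweep would pass all of them through a priority queue. We instead maintain outer approximations to the two-dimensional faces of the cap, and use the queue only $O(k)$ times.

### 5.1 The cap

Define the *height* of $\varphi$ as $h(\varphi)=-\varphi(s)$, and let
$$R=\{\varphi\in Q(Z\setminus\{s\}):h(\varphi)\ge0\}.$$
This is a simple $(d+1)$-polytope. Its *base* is the facet $h=0$, which is nonempty because it contains a multiple of $|x-s|^2$.

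The vertices of the base are the $m$ given cells. The vertices above the base are the cells we must find. By (G2), the latter have distinct heights.

**(R1)** Every site that is tight somewhere on $R$ is tight somewhere on the base. In particular, it is $s$ or a neighbor of $s$.

To prove this, suppose $\varphi\in R$ and $\varphi(z)=0$, with $z\in Z\setminus\{s\}$. Put $\psi(x)=|x-z|^2$ if $z$ is finite, and let $\psi$ be the constant polynomial $1$ if $z=\infty$. Then $\psi$ vanishes at $z$ and is positive at all other sites. Add to $\varphi$ the nonnegative multiple of $\psi$ that makes the value at $s$ zero, and rescale into $H$.

For $\eta\subseteq Z\setminus\{s\}$ with $|\eta|=d-1$, define
$$E_\eta=\{\varphi\in H:\varphi=0\text{ on }\eta\},\qquad R_\eta=R\cap E_\eta.$$
Each $R_\eta$ is empty or a two-dimensional face of $R$.

**(R2)** Every vertex of $R$ above the base is the top vertex of some $R_\eta$.

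Such a vertex has $d+1$ edges, none of them horizontal. If $d$ of them went upward, the facet they span would miss the base, contrary to (R1). So at least two go downward, and the vertex is the top of the 2-face they span. This is the observation behind Seidel's algorithm [19].

### 5.2 Labels and a local certificate

Let $A$ consist of $F$ and the non-ordinary neighbors of $s$. Thus $|A|=O(1)$. The *label* of $\varphi$ is
$$\operatorname{lab}(\varphi)=\{p\in P^\circ:\varphi(p)=0\}.$$
Let $\Lambda$ be the family of all subsets of labels of points of $R$. Let $K_0$ be the corresponding family for the base. Both contain the empty set.

The family $K_0$ consists of the ordinary subsets of the given cells, so $|K_0|=O(m)$. If $\sigma\in\Lambda\cap\mathcal D(Z)$, then $\sigma$ is tight at a point of $Q(Z\setminus\{s\})$ with $h\ge0$ and at one with $h\le0$. By convexity, $\sigma\in K_0$. It follows that $|\Lambda\setminus K_0|=k$.

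The algorithm grows a family $K$, closed under subsets, from $K_0$ to $\Lambda$. For $\sigma\in K$, write
$$\operatorname{lk}(\sigma)=\{q\in P^\circ\setminus\sigma:\sigma\cup\{q\}\in K\}.$$
For the analysis only, define the *threshold*
$$t=\min\{h(\varphi):\varphi\in R,\ \operatorname{lab}(\varphi)\notin K\},$$
with $t=\infty$ when $K=\Lambda$. The set over which we minimize is a union of faces disjoint from the base. Hence $t>0$, and a finite threshold is attained at a vertex.

We maintain the following invariant, which holds for $K=K_0$.

**(I1)** Every $\sigma\in K$ is contained in the label of a point of $R$ of height less than $t$.

**Claim 7 (certificate).** Assume (I1). Let $\sigma\in K$. Suppose $\varphi\in H$ vanishes on $\sigma$, satisfies all sites of $A\cup\operatorname{lk}(\sigma)$, and has $0\le h(\varphi)\le t$. Then $\varphi\in R$.

*Proof.* Choose $\psi\in R$ that vanishes on $\sigma$ and has $h(\psi)<t$. If $\varphi\notin R$, let $\chi$ be the last point of $R$ on the segment from $\psi$ to $\varphi$. Then $h(\chi)<t$, and some $z\in Z\setminus\{s\}$ has $\chi(z)=0$ and $\varphi(z)<0$.

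By (R1), $z$ is a neighbor of $s$. It is not in $A$, so it is ordinary. Now $\sigma\cup\{z\}\subseteq\operatorname{lab}(\chi)\in K$, so $z\in\operatorname{lk}(\sigma)$. This contradicts $\varphi(z)<0$. ∎

### 5.3 The algorithm

An *index* is a set $\eta=\sigma\cup T$ of size $d-1$, with $\sigma\in K$ and $T\subseteq A$. From now on, $\sigma$ denotes the ordinary part of the index under discussion. Each $\sigma$ has $O(1)$ indices.

For each index we store a convex polygon $\Pi_\eta$. It is *created* as the constant-size polygon
$$\{\varphi\in E_\eta: h(\varphi)\ge0,\ \varphi\ge0\text{ on }A\},$$
which is bounded because $F\subseteq A$. To *clip* it by $q\in\operatorname{lk}(\sigma)$ is to intersect it with $\{\varphi(q)\ge0\}$.

By (G1), a nonempty polygon is two-dimensional, and exactly two sites outside $\eta$ are tight at each of its vertices. By (G2), it has a unique top vertex, which lies above the base.

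Each edge lies on the line $\varphi(z)=0$ of a unique site $z\notin\eta$, possibly $s$. Put $\sigma_z=\sigma\cup\{z\}$ if $z$ is ordinary, and $\sigma_z=\sigma$ otherwise. Then $\sigma_z\in K$ and $\operatorname{lk}(\sigma_z)\subseteq\operatorname{lk}(\sigma)$.

We use two subroutines.

**Repair$(\eta)$.** While $\Pi_\eta$ has an edge that has never been scanned, scan it as follows. Let $z$ be its site. For each $q\in\operatorname{lk}(\sigma_z)$, if the edge still exists and one of its endpoints violates $q$, clip $\Pi_\eta$ by $q$. An edge that is only shortened counts as the same edge.

**Test$(\eta)$.** Check whether the top vertex of $\Pi_\eta$ satisfies all of $\operatorname{lk}(\sigma)$. If so, the test *passes*. If not, set $\Pi_\eta=\emptyset$. In either case, mark $\eta$ as *retired*.

The algorithm has three stages.

1. **Initialize.** Set $K=K_0$. For each index $\eta$:
   - Create $\Pi_\eta$.
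   - By linear programming, find a lowest vertex $W_\eta$ of the part of $\Pi_\eta$ that satisfies all of $\operatorname{lk}(\sigma)$.
   - If that part is empty, set $\Pi_\eta=\emptyset$. Otherwise, clip by the at most two sites of $\operatorname{lk}(\sigma)$ that are tight at $W_\eta$, and run Repair$(\eta)$.

   Build a heap of the nonempty polygons whose top vertex has a label outside $K_0$. The key of a polygon is the height of its top vertex.

2. **Sweep.** While the heap is nonempty, extract a polygon of minimum key, let $V$ be its top vertex, and run Test on it. If it passes and $\tau=\operatorname{lab}(V)\notin K$, perform the following *update*.
   - Add all subsets of $\tau$ to $K$.
   - For every unretired index $\eta=\sigma\cup T$ with $\sigma\subseteq\tau$, create $\Pi_\eta$ if the index is new, clip it by every site of $\tau\setminus\sigma$, and run Repair$(\eta)$.
   - Put each of these polygons in the heap with its current key, replacing any old entry. If it is empty, remove it from the heap instead.

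3. **Finish.** Run Test on every nonempty unretired polygon. Output the top vertices of all polygons that are now nonempty, without duplicates.

### 5.4 Correctness

Together with (I1), the following invariants hold after initialization and after each iteration of the sweep.

**(I2)** For every index, $R_\eta\subseteq\Pi_\eta$. Equality holds if $\eta$ is retired.

**(I3)** Every edge of every $\Pi_\eta$, with site $z$, satisfies all sites of $\operatorname{lk}(\sigma_z)$.

Both hold after initialization: clipping imposes only constraints valid on $R$, and Repair establishes (I3). We first derive two consequences of the invariants, and then show that the sweep preserves them.

**Claim 8 (completeness).** Assume (I1)–(I3). If $R_\eta$ is nonempty and its top vertex has height at most $t$, then $\eta$ is an index and $\Pi_\eta=R_\eta$.

*Proof.* Every vertex of $R_\eta$ other than the top has height less than $t$, so its label is in $K$. This and (R1) show that $\eta$ is an index.

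Call an edge of $R_\eta$ *enforced* if its defining inequality holds on all of $\Pi_\eta$. Edges with non-ordinary sites are enforced from creation, by (R1). By (I2), it suffices to show that every edge is enforced.

First we find one enforced edge. If $R_\eta$ meets the base, its base edge will do. Otherwise, let $W$ be its unique lowest vertex. There are two cases.

- Suppose $\operatorname{lab}(W)\in K_0$. Both inequalities meeting at $W$ were in the initial linear program, whose feasible region contains $R_\eta$. Hence $W_\eta=W$, and both edges at $W$ were enforced during initialization.
- Suppose $\operatorname{lab}(W)\in K\setminus K_0$. This label was added by an update with some $\tau\supseteq\operatorname{lab}(W)\supseteq\sigma$. Either $\eta$ was already retired, so that $\Pi_\eta=R_\eta$, or that update enforced both edges at $W$.

Next we propagate along the boundary. Let $e$ be an enforced edge with site $z$, and let $U$ be an endpoint of $e$ other than the top vertex. Let $z'$ be the site of the other edge at $U$. We show that this edge is enforced too, and we may assume that $z'$ is ordinary.

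We have $\sigma_z\cup\{z'\}=\operatorname{lab}(U)\in K$. Since $e$ is enforced and $R_\eta\subseteq\Pi_\eta$, the polygon $\Pi_\eta$ has an edge containing $e$. By (I3), that edge satisfies $z'$, so it ends at $U$. Thus $U$ is a vertex of $\Pi_\eta$. The only sites outside $\eta$ that are tight at $U$ are $z$ and $z'$. So the other edge of $\Pi_\eta$ at $U$ has site $z'$, as required.

Propagation through the non-top vertices reaches every edge of $R_\eta$. ∎

**Claim 9 (tests are correct).** Assume (I1)–(I3). Let $\Pi_\eta$ have top vertex $V$, with $h(V)\le t$. If Test$(\eta)$ passes, then $\Pi_\eta=R_\eta$. If it fails, then $R_\eta=\emptyset$.

*Proof.* If $R_\eta\ne\emptyset$, its top has height at most $h(V)\le t$. By Claim 8, $\Pi_\eta=R_\eta$, and so the test passes. Conversely, if the test passes, Claim 7 gives $V\in R$, so $R_\eta\ne\emptyset$. ∎

Now consider the start of an iteration, and assume that the invariants have held so far. We show that **if $t<\infty$, the heap contains a polygon with key $t$.**

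Let $V^*$ be the vertex of $R$ of height $t$. Its label is not in $K$. By (R2), it is the top of some $R_\eta$, and by Claim 8, $\Pi_\eta=R_\eta$. The index $\eta$ is not retired: a failed test would have emptied the polygon, and a passed test would have left $\operatorname{lab}(V^*)$ in $K$.

If an update has processed $\eta$, that update put the polygon in the heap. Otherwise the polygon is unchanged since initialization, and it entered the heap then because $\operatorname{lab}(V^*)\notin K_0$. A polygon leaves the heap only when it is retired or becomes empty. So it is still there.

The extracted vertex $V$ therefore always has $h(V)\le t$. By Claim 9, retiring its index preserves (I2). Creating and clipping polygons also preserve (I2).

If an update occurs, then $V\in R$ and $\operatorname{lab}(V)\notin K$, so $h(V)=t$. No other vertex of $R$ has this height, so the threshold strictly increases. The point $V$ then witnesses (I1) for all sets added to $K$.

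For (I3), suppose the update adds $q$ to $\operatorname{lk}(\sigma_z)$. Then $\sigma_z\cup\{q\}\subseteq\tau$. So the polygon is either clipped by $q$, or is retired and already equals $R_\eta$. New edges are handled by Repair. Thus all three invariants are preserved.

When the heap is empty, $t=\infty$. By Claim 9, the last stage leaves $\Pi_\eta=R_\eta$ for every index. By Claim 8, every nonempty $R_\eta$ has an index. By (R2), the output is exactly the set of vertices of $R$ above the base.

### 5.5 Running time

Put $N=|\Lambda|=O(m+k)$. Members of $\Lambda$ have at most $d+1$ elements. So even for the final links,
$$\sum_{\sigma}|\operatorname{lk}(\sigma)|=O(N),\qquad \sum_\sigma\ \sum_{q\in\operatorname{lk}(\sigma)}|\operatorname{lk}(\sigma\cup\{q\})|=O(N).\tag{4}$$
There are $O(N)$ indices and at most $k$ updates, and $\log N=O(\log n)$.

**Storing $K$.** Each $\sigma$ has a record listing every $q\in\operatorname{lk}(\sigma)$, with a pointer to the record of $\sigma\cup\{q\}$. Renumber the neighbors of $s$ by integers up to $O(m)$. Radix sorting then builds all records for $K_0$, in a sorted array, in $O(m)$ time. Later records go in a balanced search tree, at a cost of $O(\log n)$ per update. Each polygon edge stores a pointer to the record of its $\sigma_z$, which is available when the edge is created.

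**Clipping.** Store the edges of each polygon in a cyclic list, and also in a tree (T4) ordered by normal direction. Given a vertex that violates $q$, we clip by walking in both directions, deleting the edges that are wholly cut off, and inserting at most one edge. Each edge is deleted only once, so this takes constant amortized time. If the top vertex is cut off, the new top is an endpoint of the new edge.

If no violating vertex is given, a tree search finds the vertex minimizing $\varphi(q)$ in $O(\log n)$ time. This is needed only $O(1)$ times per update. Repair always supplies a violating vertex, and the first two clips in initialization act on a polygon of constant size.

**Linear programs, tests and repairs.** Each index has at most one linear program and one Test. Each costs $O(1+|\operatorname{lk}(\sigma)|)$, using (T3) for the former. A site creates an edge of a given polygon at most once, and that edge is scanned at most once. By (4), all this work totals $O(N)$.

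To decide during initialization whether a top vertex has its label in $K_0$, scan $\operatorname{lk}(\sigma_z)$ once more for one of its two edges. This also totals $O(N)$.

**The heap.** Building it takes $O(N)$ time, and updates make $O(k)$ changes to it. It remains to count extractions. We claim that for every extracted index, $\sigma$ is contained in a member of $\Lambda\setminus K_0$.

This is immediate if an earlier update processed the index. Otherwise, neither $\Pi_\eta$ nor $\operatorname{lk}(\sigma)$ has changed since initialization. The point $W_\eta$ satisfies all of $\operatorname{lk}(\sigma)$, so it lies in $\Pi_\eta$, and $h(W_\eta)\le h(V)\le t$. Claim 7 gives $W_\eta\in R_\eta$. By Claim 9, $V\in R$. The polygon entered the initial heap, so $\operatorname{lab}(V)\notin K_0$. Hence $\sigma\subseteq\operatorname{lab}(V)\in\Lambda\setminus K_0$, proving the claim.

Each member of $\Lambda\setminus K_0$ accounts for $O(1)$ indices, and each index is extracted at most once. There are therefore $O(k)$ extractions.

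Finally, radix sorting removes duplicate outputs in $O(N)$ time. The total is $O(m+k\log n)$ time and $O(m+k)$ space. This proves Lemma 6. ∎

## 6. Proof of Theorem 1

Compute $\mathcal D(M_{L+1})$ by Lemma 5. For each site, keep a doubly linked list of the cells containing it. Delete the Steiner points in the reverse of their order of acceptance, using Lemma 6. What remains is $\mathcal D(P\cup\{\infty\})$. Sorting its faces gives the Delaunay triangulation with all incidences, and hence the Voronoi diagram.

**Lemma 6 applies.** Suppose we are deleting a point $s$ of level $j$. The current set $Z$ contains $M_{j-1}$, and all its Steiner points lie in $M_j$. By (2), every finite neighbor of $s$ sees $s$ at level $j$. By Lemma 4, $s$ has $O(1)$ non-ordinary neighbors.

Write $m_s$, $k_s$ and $K_0(s)$ for the quantities associated with this deletion.

**New faces.** Each set counted by $k_s$ is a Delaunay face of $P$. It remains present through all later deletions, since deleting a site only enlarges $Q(Z)$. Each is therefore counted once, and
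$$\sum_s k_s\le f.$$

**Old cells.** A cell containing $s$ consists of $s$, a member of $K_0(s)$, and a subset of the constant-size set $A$. Thus $m_s=O(|K_0(s)|)$.

Every nonempty $\sigma\in K_0(s)$ is a Delaunay face of $P$. Fix such a face and a point $p\in\sigma$. Whenever $\sigma\in K_0(s)$, the point $p$ sees $s$ at the level of $s$. By Lemma 4, this happens for $O(1)$ points $s$ per level. The empty set contributes one per deletion. Hence
$$\sum_s m_s=O(n+fL)=O(f\log n).$$

The total time is
$$O(n\log n)+\sum_sO(m_s+k_s\log n)=O(f\log n).$$

**Space.** At any moment, the ordinary part of a cell is empty or a Delaunay face of $P$. By (2) and Lemma 4, each finite site has $O(1)$ non-ordinary neighbors. So each nonempty ordinary part occurs in $O(1)$ cells, and $O(n)$ cells have no ordinary site. There are thus $O(f)$ cells at all times, and each deletion uses $O(f)$ working space. ∎

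### Optimality for linear-size output

In every fixed dimension there are sets in general position with $f=O(n)$, for example typical uniform samples from a ball [10]. An automorphism of such a triangulation is determined by the image of one ordered $d$-simplex, so there are $O(n)$ automorphisms. The $n!$ orderings of the input therefore give $\Omega((n-1)!)$ distinct labeled outputs. Distinguishing them requires $\Omega(n\log n)$ comparisons.

### Consequences

**Corollary 10.** Fix $d\ge2$. The convex hull of $n$ points on a sphere in $\mathbb R^{d+1}$, no $d+2$ of them on a hyperplane, can be computed in $O(f\log n)$ time, where $f$ is its number of faces.

*Proof.* Project stereographically from one of the points, as in [3]. The others map to a set $P\subset\mathbb R^d$ in general position, and the boundary complex of the hull is $\mathcal D(P\cup\{\infty\})$. Apply Theorem 1. ∎

The exact Euclidean minimum spanning tree is a subgraph of the Delaunay triangulation. It too can therefore be computed in $O(f\log n)$ time in every fixed dimension.

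### Scope

For degenerate input, symbolic perturbation of $P$ gives the same bound, with $f$ the size of the perturbed triangulation. We have not optimized the dependence on $d$. Two questions remain open: whether $O(n\log n+f)$ time is possible, and whether a near-linear output-sensitive bound holds for convex hulls of arbitrary point sets.

## References

1. N. M. Amato and E. A. Ramos. On computing Voronoi diagrams by divide-prune-and-conquer. *SoCG*, 1996.
2. M. Bern, D. Eppstein and J. Gilbert. Provably good mesh generation. *J. Comput. Syst. Sci.* 48, 1994.
3. K. Q. Brown. Voronoi diagrams from convex hulls. *Inform. Process. Lett.* 9, 1979.
4. P. B. Callahan and S. R. Kosaraju. A decomposition of multidimensional point sets with applications to $k$-nearest-neighbors and $n$-body potential fields. *J. ACM* 42, 1995.
5. T. M. Chan. Output-sensitive results on convex hulls, extreme points, and related problems. *Discrete Comput. Geom.* 16, 1996.
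6. T. M. Chan, J. Snoeyink and C.-K. Yap. Primal dividing and dual pruning: output-sensitive construction of four-dimensional polytopes and three-dimensional Voronoi diagrams. *Discrete Comput. Geom.* 18, 1997.
7. B. Chazelle. An optimal convex hull algorithm in any fixed dimension. *Discrete Comput. Geom.* 10, 1993.
8. K. L. Clarkson and P. W. Shor. Applications of random sampling in computational geometry, II. *Discrete Comput. Geom.* 4, 1989.
9. O. Devillers. On deletion in Delaunay triangulations. *SoCG*, 1999. arXiv:cs/9907023.
10. R. A. Dwyer. Higher-dimensional Voronoi diagrams in linear expected time. *Discrete Comput. Geom.* 6, 1991.
11. H. Edelsbrunner and E. P. Mücke. Simulation of simplicity. *ACM Trans. Graph.* 9, 1990.
12. D. Eppstein, M. T. Goodrich and J. Z. Sun. The skip quadtree: a simple dynamic data structure for multidimensional data. *SoCG*, 2005.
13. S. Huddleston and K. Mehlhorn. A new data structure for representing sorted lists. *Acta Inform.* 17, 1982.
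14. J. Matoušek and O. Schwarzkopf. Linear optimization queries. *SoCG*, 1992.
15. N. Megiddo. Linear-time algorithms for linear programming in $\mathbb R^3$ and related problems. *SIAM J. Comput.* 12, 1983.
16. G. L. Miller, T. Phillips and D. R. Sheehy. Beating the spread: time-optimal point meshing. *SoCG*, 2011.
17. G. L. Miller and D. R. Sheehy. A new approach to output-sensitive Voronoi diagrams and Delaunay triangulations. *SoCG*, 2013. arXiv:1212.5098.
18. G. L. Miller, D. R. Sheehy and A. Velingker. A fast algorithm for well-spaced points and approximate Delaunay graphs. *SoCG*, 2013. arXiv:1304.0524.
19. R. Seidel. Constructing higher-dimensional convex hulls at logarithmic cost per face. *STOC*, 1986.
20. J. R. Shewchuk. Star splaying: an algorithm for repairing Delaunay triangulations and convex hulls. *SoCG*, 2005.
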